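\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\mathrm i}
\newcommand{\bz}{\mathbf z}
\newcommand{\bm}{\mathbf m}
\newcommand{\be}{\mathbf e}
\newcommand{\bM}{\mathbf M}
\newcommand{\bo}{\boldsymbol\omega}
\newcommand{\bv}{\boldsymbol\varpi}
\newcommand{\br}{\boldsymbol\rho}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title{Selection of standing waves at small energy for the Nonlinear Schr\"odinger Equation with a generic potential}
\author{Claude}
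\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cuccagna and Maeda proved that small $H^1$ solutions of the three dimensional NLS with a trapping potential split into one standing wave and a free wave, provided that a Fermi Golden Rule (FGR) holds for every minimal resonant monomial. We remove this hypothesis for generic potentials. For each $p\ge1$ there is an open dense set of Schwartz potentials for which the splitting holds for every nonlinearity $g(|u|^2)u$ with $g^{(p)}(0)\neq0$. This covers the cubic and the quintic equation. The proof has two parts. We show that one nonzero FGR coefficient for each pair of eigenvalues, at any order, is enough. We then show that this condition is generic, by inserting narrow, almost resonant wells into the potential.
\end{abstract}

\section{Introduction}

We study the small solutions of the nonlinear Schr\"odinger equation (NLS)
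\begin{equation}\label{nls}
\im\partial_tu=Hu+f(u),\qquad f(u):=g(|u|^2)u,\qquad (t,x)\in\R^{1+3},
\end{equation}
where $H=-\Delta+V$ and $V$ lies in the real Schwartz space $\mathcal S$. As in \cite{CM20}, we always take $g\in C^\infty(\R,\R)$ with $g(0)=0$ and
\begin{equation}\label{growth}
|g^{(n)}(s)|\le C_n\langle s\rangle^{2-n}\quad\text{for all }n\ge0 .
\end{equation}
If $\epsilon:=\|u(0)\|_{H^1}$ is small, the solution is global and belongs to $C(\R,H^1)\cap L^2_{\rm loc}(\R,W^{1,6})$. Conservation of mass and energy gives $\|u(t)\|_{H^1}\sim\epsilon$ for all $t$; see \cite{Caz}.

The decomposition of such solutions into a standing wave and radiation was proved in \cite{GNT} for one eigenvalue, in \cite{SW,TY} for two, and by Cuccagna and Maeda \cite{CM15,CM20,CMnote} for any number of simple eigenvalues. With two or more eigenvalues, all these results assume a nonlinear Fermi Golden Rule (FGR), a condition which goes back to Sigal \cite{Sigal}. The introduction of \cite{CM15} states two expectations: that the FGR holds for generic $V$, and that a vanishing coefficient can be compensated at a higher order. The second is also mentioned in \cite{Gang}. The genericity results in \cite{BC,CM20} vary the nonlinearity, and the one in \cite{CM20} needs a further hypothesis on $V$. They do not apply to a fixed equation such as the cubic NLS. The purpose of this paper is to carry out the passage to higher order and to deduce an unconditional theorem for generic $V$.

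We begin with the spectral assumptions. The second depends on an integer $K\ge1$. For $\bm\in\Z^N$ we write $|\bm|=(|m_1|,\dots,|m_N|)$ and $\|\bm\|=\sum_j|m_j|$.

\begin{assumption}\label{A1}
The threshold is regular: if $Hu=0$ and $u=O(|x|^{-1})$, then $u=0$.
\end{assumption}

\begin{assumption}\label{A2}
The eigenvalues $\omega_1<\dots<\omega_N<0$ of $H$ are simple, and $\bo=(\omega_1,\dots,\omega_N)$ satisfies $\bm\cdot\bo\ne0$ whenever $0<\|\bm\|\le4K+2$.
\end{assumption}

Let $\phi_j$ be real normalized eigenfunctions, and let $P_c$ be the projection onto their orthogonal complement. We use the spaces $L^{2,s}=\langle x\rangle^{-s}L^2$, $H^{1,s}=\langle x\rangle^{-s}H^1$ and $X_s=\langle x\rangle^{-s}H^2$. Note that $X_sX_{s'}\subset X_{s+s'}$. We write $R(\lambda)=(H-\lambda)^{-1}$ off the spectrum, and $R(\lambda)=(H-\lambda-\im0)^{-1}$ for $\lambda>0$. For $\lambda>0$ and $\theta\in S^2$, the distorted plane waves and the distorted Fourier transform are
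\[
e(x,\lambda,\theta)=(1-R(\lambda)V)e^{-\im\sqrt\lambda\,\theta\cdot x},\qquad
\Gamma(\lambda)G(\theta)=\frac{\lambda^{1/4}}{4\pi^{3/2}}\int G(x)e(x,\lambda,\theta)\,dx .
\]

Our FGR involves two modes at a time. Fix $j<k$ and set
\[
\lambda_n=\omega_k+n(\omega_k-\omega_j),\qquad \mu_n=\omega_j-n(\omega_k-\omega_j),\qquad c_q=g^{(q)}(0)/q! .
\]
Consider formal series $U=\sum\tau^nU_n$ and $W=\sum\tau^nW_n$ with $U_0=\phi_k$ and $W_0=\phi_j$. For $1\le n\le K$ define recursively
\begin{equation}\label{rec}
\begin{aligned}
G_n&=[\tau^n]\sum_{q\ge1}c_q\tau^qU^{q+1}W^q,& U_n&=-R(\lambda_n)G_n,\\
G_n'&=[\tau^n]\sum_{q\ge1}c_q\tau^qW^{q+1}U^q,& W_n&=-R(\mu_n)G'_n,
\end{aligned}
\end{equation}
where $[\tau^n]$ denotes the coefficient of $\tau^n$. By Assumption \ref{A2}, $\lambda_n$ and $\mu_n$ are neither $0$ nor eigenvalues. Since $\mu_n<0$ and every product contains a factor $W_i$, induction gives $U_n\in X_{-1}$ and $G_n,G_n',W_n\in\bigcap_sX_s$.

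\begin{assumption}\label{A3}
For each pair $j<k$ there is $n\le K$ with $\lambda_n>0$ and $\Gamma(\lambda_n)G_n\ne0$.
\end{assumption}

\begin{remark}
For the first $n$ with $\lambda_n>0$, the index $\bm=(n+1)\be_k-n\be_j$ is minimal resonant in the sense of \cite{CM20}, and $G_n$ is the function called $G_\bm$ there. So the hypotheses of \cite{CM20} imply ours for $K$ large. Assumption \ref{A3} is weaker in two ways. It ignores the monomials involving three or more modes, and it allows any finite number of coefficients to vanish. The second point is essential if $g'(0)=0$. In that case $G_1=g'(0)\phi_j\phi_k^2=0$, so the FGR of \cite{CM20} fails whenever $2\omega_k>\omega_j$ for some pair.
\end{remark}

The function $G_n$ is a polynomial in the $c_q$. More precisely,
\begin{equation}\label{part}
G_n=\sum_{\gamma\vdash n}c^\gamma G_\gamma,\qquad c^\gamma=\prod_{q\in\gamma}c_q ,
\end{equation}
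where $\gamma$ runs over the partitions of $n$ and $G_\gamma$ does not depend on $g$.

\begin{lemma}\label{lem:spec}
For each $K$, Assumptions \ref{A1} and \ref{A2} hold on an open dense subset of $\mathcal S$. On this set $N$ is locally constant. The $\omega_j$, the $\phi_j\in X_s$ (with suitable signs) and the functions $\Gamma(\lambda_n)G_\gamma$ depend continuously on $V$.
\end{lemma}
The proof is in Appendix \ref{app}. The next result is the key to genericity.

\begin{proposition}\label{prop:gen}
Let $V\in C_c^\infty$ satisfy Assumptions \ref{A1} and \ref{A2}. Let $j<k$ and $n\le K$, with $\lambda_n>0$. Then every neighborhood of $V$ in $\mathcal S$ contains a compactly supported potential for which the functions $\Gamma(\lambda_n)G_\gamma$, $\gamma\vdash n$, are linearly independent in $L^2(S^2)$.
\end{proposition}
\proof See Section \ref{sec:gen}.\qed

\medskip
We next extend the refined profile of \cite{CM20} beyond the first resonances. For $\bz\in\C^N$ let $\|\bz\|=\sum|z_j|$ and
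\[
\br=(|z_1|^2,\dots,|z_N|^2),\qquad Q(\bz)=\sum_{j<k}|z_jz_k| .
\]
Let $\bz^\bm=\prod_j z_j^{(m_j)}$, where $z^{(m)}=z^m$ for $m\ge0$ and $z^{(m)}=\bar z^{-m}$ for $m<0$. Set
\[
\bM=\Big\{\bm\in\Z^N\ \Big|\ \sum_j m_j=1,\ \|\bm\|\le2K+1\Big\},\qquad \bM_+=\{\bm\in\bM\mid\bm\cdot\bo>0\}.
\]
The numbers $\bm\cdot\bo$, $\bm\in\bM$, are distinct and nonzero.

For a compact interval $I\subset(0,\infty)$, let $Y_I$ be the space of $B\in P_cL^2$ whose transform $\lambda\mapsto\Gamma(\lambda)B$ is supported in $I$ and lies in $H^2(\R,L^2(S^2))$, with the latter norm. We fix disjoint intervals $I_\bm$, $\bm\in\bM_+$, with $\bm\cdot\bo$ in the interior of $I_\bm$, and write $Y_\bm=Y_{I_\bm}$.

\begin{proposition}[Refined Profile]\label{prop:rp}
Under Assumptions \ref{A1}--\ref{A3} there are $C^1$ maps
\[
\psi_\bm(\br)\in X_{10}\ \ (\bm\in\bM),\qquad B_\bm(\br)\in Y_\bm\ \ (\bm\in\bM_+),\qquad \bv(\br)\in\R^N,
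\]
defined near $0\in\R^N$, with $\psi_{\be_j}(0)=\phi_j$ and $\bv(0)=\bo$, which have the following properties. Set
\[
\Phi(\bz)=\sum_{\bM}\bz^\bm\psi_\bm(\br),\quad Z(\bz)=(-\im\varpi_j(\br)z_j)_{j},\quad \beta_\bm(\bz)=\bz^\bm B_\bm(\br),\quad b(\bz)=\sum_{\bM_+}\|\beta_\bm\|_{Y_\bm}.
\]
Then, for small $\bz$,
\begin{gather}
H\Phi+f(\Phi)-\im D\Phi(\bz)Z(\bz)=\sum_{\bM_+}\beta_\bm+\mathcal R,\qquad \|\mathcal R\|_{X_{10}}\lesssim\|\bz\|Q(\bz)^{K+1},\label{rp1}\\
\|\beta_\bm\|_{Y_\bm}\lesssim\|\Gamma(\bm\cdot\bo)\beta_\bm\|_{L^2(S^2)},\label{rp2}\\
Q(\bz)^{K+1}\lesssim\|\bz\|\,b(\bz).\label{rp3}
\end{gather}
\end{proposition}
\proof See Section \ref{sec:rp}.\qed

\begin{corollary}
For small $z\in\C$ let $\phi_j(z):=\Phi(z\be_j)=z\phi_j+O(|z|^3)$. Then $e^{-\im\varpi_j(|z|^2\be_j)t}\phi_j(z)$ solves \eqref{nls}.
\end{corollary}
\begin{proof}
On the coordinate axes $Q$ and all the $\beta_\bm$ vanish, so the right side of \eqref{rp1} is zero.
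\end{proof}

These are the usual standing waves bifurcating from the eigenvalues. We can now state the main results. When $N=0$, the standing wave is omitted and $r_+=0$.

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{A1}--\ref{A3} hold for some $K$. Then there are $\delta_0,C>0$ with the following property. If $\epsilon=\|u(0)\|_{H^1}<\delta_0$, there are $j\in\{1,\dots,N\}$, $z\in C^1(\R,\C)$, $\eta_+\in H^1$ and $r_+\ge0$ such that
\begin{gather*}
\lim_{t\to+\infty}\|u(t)-\phi_j(z(t))-e^{\im t\Delta}\eta_+\|_{H^1}=0,\qquad \lim_{t\to+\infty}|z(t)|=r_+,\\
C^{-1}\epsilon^2\le r_+^2+\|\eta_+\|_{H^1}^2\le C\epsilon^2 .
\end{gather*}
\end{theorem}

\begin{theorem}\label{thm:gen}
For every $p\ge1$ there is an open dense set $\mathcal O_p\subset\mathcal S$ such that the conclusion of Theorem \ref{thm:main} holds for every $V\in\mathcal O_p$ and every $g$ with $g^{(p)}(0)\ne0$. In particular, for $V$ in the residual set $\bigcap_p\mathcal O_p$, it holds for every $g$ that does not vanish to infinite order at $0$.
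\end{theorem}

\begin{remark}
Theorem \ref{thm:gen} applies to $\pm|u|^2u$ and $\pm|u|^4u$. Some condition on $g$ is necessary. If $g=0$ near $0$ and $N\ge2$, small superpositions of two linear bound states solve \eqref{nls} and violate the conclusion. Thus, for $V\in\bigcap_p\mathcal O_p$ with $N\ge2$ and for real analytic $g$, selection holds if and only if $g\not\equiv0$.

We do not decide whether selection holds for \emph{every} potential. For instance, we do not exclude that all the coefficients $\Gamma(\lambda_n)G_n$ vanish for some exceptional $V$. Multiple eigenvalues and flat $g$ are not treated either.
\end{remark}

Section \ref{sec:lin} contains the linear estimates, and Section \ref{sec:main} the proof of Theorem \ref{thm:main}. The refined profile is built in Section \ref{sec:rp}. Proposition \ref{prop:gen} and Theorem \ref{thm:gen} are proved in Section \ref{sec:gen}.

We now sketch the argument. The ansatz for $\Phi$ and the expansion of $f(\Phi)$ are taken from \cite{CM20}, where the construction stops at the first resonant indices. Here we split each resonant source into a part that radiates at the nonlinear frequency $\bm\cdot\bv$ and a part that does not. The second part is absorbed into $\Phi$ by Agmon's division theorem. Only the radiating parts $\beta_\bm$ remain, and we need no information on where they vanish, apart from \eqref{rp3}.

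Next we write $u=\Phi(\bz)+\eta$. Since $\eta$ is bounded in $L^2$, so is $\int_0^Te^{\im tH}\beta_\bm\,dt$, up to errors. As $\beta_\bm$ oscillates at a frequency close to $\bm\cdot\bo$, Plancherel's theorem then bounds $\beta_\bm$ in $L^2_t$. This step replaces the Darboux coordinates and the Lyapunov function of \cite{CM20}.

For Proposition \ref{prop:gen} we add to $V$ a few narrow wells, each close to having a zero energy resonance. This is the scaling that produces point interactions \cite{AGHH}, but we stay farther from the resonance. In our regime the wells hardly affect the eigenvalues, yet they dominate all the nonlinear integrals, which become explicit. Analyticity in the coupling constant carries the conclusion back to small perturbations of $V$.

\section{Linear estimates}\label{sec:lin}

Let $R_0$ and $\Gamma_0$ be the operators for $V=0$, and let $R_-(\lambda)=(H-\lambda+\im0)^{-1}$. All bounds are uniform for $\lambda$ in compact subsets of $(0,\infty)$. We use the following known facts.

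\begin{itemize}
\item[(F1)] (\cite{Ag,JK}) If $s>l+\frac12$, the operators $R(\lambda),R_-(\lambda):L^{2,s}\to X_{-s}$ and $\Gamma(\lambda)=\Gamma_0(\lambda)(1-VR(\lambda)):L^{2,s}\to L^2(S^2)$ are $C^l$ in $\lambda>0$. We have $R-R_-=2\pi\im\Gamma^*\Gamma$. The map $G\mapsto\Gamma(\cdot)G$ annihilates the $\phi_j$. It extends to a unitary map from $P_cL^2$ onto $L^2(\R_+,L^2(S^2))$, which turns $H$ into multiplication by $\lambda$. Off the spectrum, $R(\lambda):L^{2,s}\to X_s$ is analytic for all $s$.
\item[(F2)] (\cite[Theorem 3.2]{Ag}) If $s>\frac12$, $G\in L^{2,s}$ and $\Gamma_0(\lambda)G=0$, then $\|R_0(\lambda)G\|_{X_{s-1}}\lesssim\|G\|_{L^{2,s}}$.
\item[(F3)] (\cite{KT,Y}) Under Assumption \ref{A1},
\[
\Big\|e^{-\im tH}P_cv+\int_0^te^{-\im(t-s)H}P_cF\,ds\Big\|_{L^\infty H^1\cap L^2W^{1,6}}\lesssim\|v\|_{H^1}+\|F\|_{L^2W^{1,6/5}} .
\]
\end{itemize}

If $\Gamma(\lambda)G=0$ and $w=R(\lambda)G$, then $w=R_0(\lambda)(G-Vw)$ and $\Gamma_0(\lambda)(G-Vw)=0$. So (F1) and (F2) give, for $s\ge1$,
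\begin{equation}\label{div}
\Gamma(\lambda)G=0\ \Longrightarrow\ R(\lambda)G=R_-(\lambda)G\ \text{ and }\ \|R(\lambda)G\|_{X_{s-1}}\lesssim\|G\|_{L^{2,s}} .
\end{equation}
For $w\in X_1$ we have $\Gamma(\lambda)(H-\lambda)w=0$ and $R(\lambda)(H-\lambda)w=w$, by density of $C_c^\infty$. Hence
\begin{equation}\label{apriori}
\|w\|_{X_{s-1}}\lesssim\|(H-\lambda)w\|_{L^{2,s}}\quad\text{for }w\in X_1 .
\end{equation}
Let $\iota a(\theta)=\overline{a(-\theta)}$. By (F1),
\[
\Gamma\bar G=\iota\,\Gamma_0(1-VR_-)G=\iota(1+2\pi\im\,\Gamma_0V\Gamma^*)\Gamma G,
\]
and $\Gamma_0V\Gamma^*$ is smooth in $\lambda$ as an operator on $L^2(S^2)$. So complex conjugation preserves $\ker\Gamma(\lambda)$ and is bounded on $Y_I$. On $Y_I$ we set $\Gamma(\lambda)=0$ for $\lambda\notin I$. By Sobolev embedding in $\lambda$,
\begin{equation}\label{lip}
\|\Gamma(\lambda)-\Gamma(\lambda')\|_{Y_I\to L^2(S^2)}\lesssim\min(1,|\lambda-\lambda'|).
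\end{equation}

\begin{lemma}[Splitting]\label{lem:split}
Let $\lambda_*$ be interior to $I$. For $\lambda$ near $\lambda_*$ there are operators $\Pi(\lambda):L^{2,30}\to Y_I$ and $\mathcal T(\lambda):L^{2,30}\to X_{10}$, acting between real valued functions and $C^1$ in $\lambda$, such that
\[
(H-\lambda)\mathcal T(\lambda)G=G-\Pi(\lambda)G,\qquad \Gamma(\lambda)\Pi(\lambda)G=\Gamma(\lambda)G,\qquad \|\Pi(\lambda)G\|_{Y_I}\lesssim\|\Gamma(\lambda)G\|_{L^2(S^2)}.
\]
If $\Gamma(\lambda)G=0$, then $\mathcal T(\lambda)G=R(\lambda)G$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(I)$ equal to $1$ near $\lambda_*$, and set $Ea=\int\chi(\mu)\Gamma(\mu)^*a\,d\mu$. Then $\Gamma(\mu)Ea=\chi(\mu)a$, so $E:L^2(S^2)\to Y_I$ is bounded.

We claim that $E:C^{20}(S^2)\to L^{2,20}$ is also bounded. Write $\Gamma^*=\Gamma_0^*-R_{0,-}V\Gamma^*$. The first term contributes a function whose ordinary Fourier transform is in $C_c^{20}$. In the second term, $V\Gamma(\mu)^*a$ is smooth in $\mu$ with values in every $L^{2,s}$, and $R_{0,-}(\mu)$ has kernel $e^{-\im\sqrt\mu|x-y|}/(4\pi|x-y|)$. Integration by parts in $\sqrt\mu$ gains any power of $\langle x-y\rangle^{-1}$. This proves the claim.

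The Fourier transform maps $L^{2,30}$ into $C^{28}$. So, by (F1), $\Gamma(\lambda):L^{2,30}\to C^{20}(S^2)$ is $C^2$ in $\lambda$. Therefore $\Pi(\lambda)G:=\Re E\Gamma(\lambda)G$ is $C^2$ in $\lambda$ with values in $Y_I\cap L^{2,20}$, and obeys the stated bound. For real $G$, the function $G-\Pi(\lambda)G$ is the real part of $G-E\Gamma(\lambda)G\in\ker\Gamma(\lambda)$, so it lies in this kernel. By \eqref{div},
\[
\mathcal T(\lambda)G:=R(\lambda)(G-\Pi(\lambda)G)
\]
is real and bounded in $X_{19}$.

It remains to check the regularity of $\mathcal T$. Its difference quotient $d(\lambda,\lambda')$ satisfies
\[
(H-\lambda)d(\lambda,\lambda')=\mathcal T(\lambda')-\frac{\Pi(\lambda')-\Pi(\lambda)}{\lambda'-\lambda}.
\]
By \eqref{apriori}, $\mathcal T$ is Lipschitz into $X_{18}$. The right side is then Lipschitz in $\lambda'$ into $L^{2,18}$. By \eqref{apriori} again, $d$ is Lipschitz in $\lambda'$ into $X_{17}$, and by symmetry also in $\lambda$. So $d$ extends continuously to the diagonal, and $\mathcal T$ is $C^1$.
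\end{proof}

Elements of $Y_I$ need not be localized in space, so we do not use the endpoint norm for $\eta$. On a time interval $(0,T)$ we set
\[
\mathrm{Stz}=L^\infty H^1\cap L^4W^{1,3}\cap L^2H^{1,-3}.
\]
By H\"older and Sobolev,
\[
L^\infty H^1\cap L^2W^{1,6}\subset\mathrm{Stz}\subset L^4L^6\cap L^8W^{1,12/5}\subset L^4L^6\cap L^8L^{12}.
\]

\begin{lemma}\label{lem:force}
With constants independent of $T$, we have
\begin{equation}\label{upper}
\Big\|\int_0^Te^{\im sH}\beta\,ds\Big\|_{H^1}+\Big\|\int_0^te^{-\im(t-s)H}\beta\,ds\Big\|_{\mathrm{Stz}}\lesssim\|\beta\|_{L^2Y_I}.
\end{equation}
If $\beta\in C^1([0,T],Y_I)$ and $\lambda_*\in I$, then
\begin{equation}\label{lower}
\|\Gamma(\lambda_*)\beta\|_{L^2_tL^2(S^2)}\lesssim\Big\|\int_0^Te^{\im sH}\beta\,ds\Big\|_{L^2}+\|\im\dot\beta-\lambda_*\beta\|_{L^2Y_I}+\|\beta\|_{L^\infty Y_I}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\beta(\lambda)=\int_0^Te^{\im s\lambda}\beta(s)\,ds\in Y_I$. By (F1),
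\begin{equation}\label{planch}
\Big\|\int_0^Te^{\im sH}\beta\,ds\Big\|_{L^2}^2=\int_\R\|\Gamma(\lambda)\tilde\beta(\lambda)\|_{L^2(S^2)}^2\,d\lambda .
\end{equation}
By Plancherel's theorem in time this is $\lesssim\|\beta\|^2_{L^2Y_I}$. The $H^1$ and $L^2$ norms are equivalent on functions with spectrum in $I$. This bounds the first term of \eqref{upper} and the $L^\infty H^1$ part of the second. The $L^4W^{1,3}$ part follows from (F3) and the Christ--Kiselev lemma \cite{CK}, which allows the restriction to $s<t$ because $4>2$.

For $B\in Y_I$ we have $e^{-\im tH}B=\int e^{-\im t\lambda}\Gamma(\lambda)^*\Gamma(\lambda)B\,d\lambda$. By (F1) and $H\Gamma^*=\lambda\Gamma^*$, the operator $\Gamma(\lambda)^*$ is $C^2$ in $\lambda$ into $X_{-3}$. Two integrations by parts give $\|e^{-\im tH}B\|_{H^{1,-3}}\lesssim\langle t\rangle^{-2}\|B\|_{Y_I}$. Young's inequality completes the proof of \eqref{upper}.

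For \eqref{lower}, integrate by parts in $s$:
\[
(\lambda-\lambda_*)\tilde\beta(\lambda)=\int_0^Te^{\im s\lambda}(\im\dot\beta-\lambda_*\beta)\,ds-\im\big[e^{\im s\lambda}\beta(s)\big]_0^T .
\]
The function $\min(1,|y|)/|y|$ is in $L^2(\R)\cap L^\infty(\R)$. So \eqref{lip} and Plancherel's theorem give
\[
\|(\Gamma(\lambda)-\Gamma(\lambda_*))\tilde\beta(\lambda)\|_{L^2_\lambda L^2(S^2)}\lesssim\|\im\dot\beta-\lambda_*\beta\|_{L^2Y_I}+\|\beta\|_{L^\infty Y_I}.
\]
Finally, $\|\Gamma(\lambda_*)\tilde\beta\|_{L^2_\lambda L^2(S^2)}=\sqrt{2\pi}\,\|\Gamma(\lambda_*)\beta\|_{L^2_tL^2(S^2)}$. Together with \eqref{planch} this proves \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

By Proposition \ref{prop:rp}, $\Phi(0)=0$ and $D\Phi(\bz)\mathbf w=\sum_j w_j\phi_j+O(\|\bz\|^2\|\mathbf w\|)$ in $X_{10}$. The inverse function theorem gives a unique small $\bz\in C^1(\R,\C^N)$ such that
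\[
\eta:=u-\Phi(\bz)\in P_cH^1,\qquad \|\bz\|+\|\eta\|_{H^1}\sim\|u\|_{H^1}\sim\epsilon .
\]
Set $\mathbf v=\dot\bz-Z(\bz)$. By \eqref{rp1},
\begin{equation}\label{eta}
\im\dot\eta+\im D\Phi(\bz)\mathbf v=H\eta+\sum_{\bM_+}\beta_\bm+\mathcal E,\qquad\mathcal E:=f(\Phi+\eta)-f(\Phi)+\mathcal R .
\end{equation}

\begin{theorem}[Main Estimates]\label{thm:est}
For small $\epsilon$ and all $T>0$,
\[
a(T):=\|\eta\|_{\mathrm{Stz}(0,T)}+\|b(\bz)\|_{L^2(0,T)}\lesssim\epsilon .
\]
\end{theorem}

The proof uses two lemmas. Write $a=a(T)$ and $\Theta=\epsilon^2a+\epsilon(a^2+a^4)$. All time norms are taken over $(0,T)$.

\begin{lemma}\label{lem:err}
We have $\|\mathcal E\|_{L^2W^{1,6/5}}+\|\mathbf v\|_{L^2}\lesssim\Theta$ and $\|\mathbf v\|_{L^\infty}\lesssim\epsilon^3$.
\end{lemma}

\begin{proof}
By \eqref{growth}, $|Df(u)|\lesssim|u|^2+|u|^4$ and $|D^2f(u)|\lesssim|u|+|u|^3$. Since $\Phi$ is bounded, $F=f(\Phi+\eta)-f(\Phi)$ satisfies $|F|\lesssim(|\Phi|^2+|\eta|^2+|\eta|^4)|\eta|$ and
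\[
|F|+|\nabla F|\lesssim|\Phi|(|\Phi|+|\nabla\Phi|)(|\eta|+|\nabla\eta|)+(|\eta|^2+|\eta|^4)(|\eta|+|\nabla\eta|+|\nabla\Phi|).
\]
By H\"older's inequality,
\[
\|F\|_{W^{1,6/5}}\lesssim\epsilon^2\|\eta\|_{H^{1,-3}}+\epsilon\big(\|\eta\|_{L^6}^2+\|\eta\|_{L^{12}}^4\big),\qquad\|F\|_{L^{6/5}}\lesssim\epsilon^3 .
\]
By \eqref{rp1} and \eqref{rp3}, $\|\mathcal R\|_{W^{1,6/5}}\lesssim\epsilon^2b$. This bounds $\mathcal E$. Now pair \eqref{eta} with the $\phi_j$. Since $\eta$ and the $\beta_\bm$ are orthogonal to them, we get $\|\mathbf v\|\lesssim\|\mathcal E\|_{L^{6/5}}$.
\end{proof}

Applying $P_c$ to \eqref{eta}, we obtain
\begin{equation}\label{eta2}
\im\dot\eta=H\eta+\sum_{\bM_+}\beta_\bm+P_c\mathcal E',\qquad\mathcal E'=\mathcal E-\im D\Phi(\bz)\mathbf v,\qquad\|\mathcal E'\|_{L^2W^{1,6/5}}\lesssim\Theta .
\end{equation}

\begin{lemma}\label{lem:fgr}
We have $\|b(\bz)\|_{L^2}\lesssim\epsilon+\Theta$.
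\end{lemma}

\begin{proof}
By Duhamel's formula,
\[
\sum_{\bM_+}\int_0^Te^{\im sH}\beta_\bm\,ds=\im\big(e^{\im TH}\eta(T)-\eta(0)\big)-\int_0^Te^{\im sH}P_c\mathcal E'\,ds .
\]
By (F3) the right side is $O(\epsilon+\Theta)$ in $L^2$. The summands on the left are mutually orthogonal, because the $I_\bm$ are disjoint. So each of them is $O(\epsilon+\Theta)$.

The flow of $Z$ preserves $\br$. Therefore
\[
\im\partial_t\beta_\bm-(\bm\cdot\bo)\beta_\bm=\bm\cdot(\bv-\bo)\,\beta_\bm+\im D\beta_\bm(\bz)\mathbf v .
\]
We have $|\bv-\bo|\lesssim\epsilon^2$. Since $\|\bm\|\ge3$ on $\bM_+$, we also have $\|D\beta_\bm\|\lesssim\epsilon^2$ and $\|\beta_\bm\|_{Y_\bm}\lesssim\epsilon^3$. So the right side is $O(\Theta)$ in $L^2Y_\bm$. Now apply \eqref{rp2} and \eqref{lower} with $\lambda_*=\bm\cdot\bo$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
By \eqref{eta2}, (F3) and \eqref{upper}, $\|\eta\|_{\mathrm{Stz}}\lesssim\epsilon+\|b\|_{L^2}+\Theta$. With Lemma \ref{lem:fgr} this gives
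\[
a\lesssim\epsilon+\epsilon^2a+\epsilon(a^2+a^4).
\]
The function $a(T)$ is finite and continuous, and $a(0^+)\lesssim\epsilon$. The claim follows by a continuity argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:est}, \eqref{eta2}, (F3) and \eqref{upper}, $e^{\im tH}\eta(t)$ converges in $H^1$ to some $\eta_\infty\in P_cH^1$. Since $Ve^{-\im tH}\eta_\infty\in L^2W^{1,6/5}$, the free Strichartz estimates give $\eta_+\in H^1$ with $\|\eta(t)-e^{\im t\Delta}\eta_+\|_{H^1}\to0$.

The function $b(\bz(t))$ is square integrable, and it is Lipschitz because $\dot\bz$ is bounded. So it tends to $0$, and \eqref{rp3} gives $Q(\bz(t))\to0$.

The functions $\Phi(\bz(t))$ stay in a compact subset of $L^2$, while $\eta(t)\rightharpoonup0$. Conservation of mass then shows that $\|\Phi(\bz(t))\|_{L^2}$ has a limit. If the limit is $0$, then $\bz(t)\to0$ and any $j$ will do. Otherwise $\|\bz(t)\|$ is eventually bounded below. Since $Q\to0$ and $\bz$ is continuous, there is then one $j$ such that $z_k(t)\to0$ for all $k\ne j$.

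In both cases $\Phi(\bz)-\phi_j(z_j)\to0$ in $H^1$. The quantity $\|\phi_j(z)\|_{L^2}^2=|z|^2\|\psi_{\be_j}(|z|^2\be_j)\|_{L^2}^2$ is strictly increasing in $|z|$ near $0$, so $|z_j(t)|$ converges. The last inequality of the theorem follows by letting $t\to\infty$ in $\|\bz\|+\|\eta\|_{H^1}\sim\epsilon$.
\end{proof}

\section{The refined profile}\label{sec:rp}

\begin{proof}[Proof of Proposition \ref{prop:rp}]
\emph{Expansion of the nonlinearity.} Let $\psi=(\psi_\bm)_{\bm\in\bM}$ be real functions in a bounded subset of $X_{10}$, and let $\Phi=\sum\bz^\bm\psi_\bm$. We have
\begin{equation}\label{mono}
\bz^{\bm_1}\cdots\bz^{\bm_l}=\br^{\mathbf n}\bz^{\bm_1+\dots+\bm_l},\qquad2\mathbf n=\sum_i|\bm_i|-\Big|\sum_i\bm_i\Big| .
\end{equation}
Write $|\Phi|^2=p_0+p_1$, where
\[
p_0=\sum_\bm\br^{|\bm|}\psi_\bm^2,\qquad p_1=\sum_{\bm\ne\bm'}\bz^\bm\bz^{-\bm'}\psi_\bm\psi_{\bm'} .
\]
For $\bm\ne\bm'$ the vector $\bm-\bm'$ has at least two nonzero entries, so $\|p_1\|_{X_{10}}\lesssim Q$. If $\sum m_j=1$ and $\bm\notin\bM$, the negative entries of $\bm$ add up to at most $-K-1$. Pairing them with positive entries gives $|\bz^\bm|\le\|\bz\|Q^{K+1}$. Taylor's formula at $p_0$ and \eqref{mono} now yield, in $X_{10}$,
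\begin{equation}\label{taylor}
\begin{aligned}
f(\Phi)&=\sum_{q=0}^K\frac{g^{(q)}(p_0)}{q!}p_1^q\,\Phi+O(\|\bz\|Q^{K+1})\\
&=\sum_{\bM}\bz^\bm g_\bm(\br,\psi)+O(\|\bz\|Q^{K+1}).
\end{aligned}
\end{equation}
Here $g_\bm$ collects the terms with monomial $\bz^\bm$. Each such term is a smooth function of $p_0$, times a power of $\br$, times at least three factors $\psi_{\bm'}$. For $q=0$ this uses $g(0)=0$. Hence $g_\bm$ is a smooth map from $\R^N\times X_{10}^{\bM}$ to $X_{30}$, real valued for real $\psi$.

At $\br=0$ we have $p_0=0$, and only the products with $\mathbf n=0$ in \eqref{mono} survive. Thus
\begin{equation}\label{g0}
g_\bm(0,\psi)=\sum_{q=1}^Kc_q\sum\psi_{\bm_0}\prod_{i=1}^q\psi_{\bm_i}\psi_{\bm_i'},
\end{equation}
where the inner sum is over the indices with
\[
\bm_0+\sum_{i\ge1}(\bm_i-\bm'_i)=\bm,\qquad|\bm_0|+\sum_{i\ge1}(|\bm_i|+|\bm_i'|)=|\bm| .
\]
In particular $g_{\be_j}(0,\psi)=0$, and $g_\bm(0,\psi)$ involves only the $\psi_{\bm'}$ with $\|\bm'\|<\|\bm\|$.

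\emph{The equations.} Let $\Pi_\bm$ and $\mathcal T_\bm$ be given by Lemma \ref{lem:split} with $I=I_\bm$ and $\lambda_*=\bm\cdot\bo$. Let $P_j^\perp$ be the projection onto $\phi_j^\perp$. Set $\varpi_j=\omega_j+\int g_{\be_j}\phi_j\,dx$ and consider the system
\begin{equation}\label{system}
\psi_\bm=\begin{cases}\phi_j-(H-\varpi_j)^{-1}P_j^\perp g_{\be_j}&\text{if }\bm=\be_j,\\
-\mathcal T_\bm(\bm\cdot\bv)g_\bm&\text{if }\bm\in\bM_+,\\
-R(\bm\cdot\bv)g_\bm&\text{otherwise.}\end{cases}
\end{equation}
By Assumption \ref{A2} and Lemma \ref{lem:split}, the right side is a $C^1$ function of $(\br,\psi)$ near $\br=0$. At $\br=0$ we have $\bv=\bo$, and by \eqref{g0} the system is strictly triangular in $\|\bm\|$. So it has a unique solution $\psi(0)$, and its linearization in $\psi$ is invertible. The implicit function theorem gives a $C^1$ solution $\psi(\br)$.

Set $B_\bm=\Pi_\bm(\bm\cdot\bv)g_\bm$ for $\bm\in\bM_+$. Then $(H-\bm\cdot\bv)\psi_\bm+g_\bm$ equals $B_\bm$ on $\bM_+$ and vanishes on $\bM\setminus\bM_+$. Since $\im D\Phi\,Z=\sum(\bm\cdot\bv)\bz^\bm\psi_\bm$, \eqref{taylor} gives \eqref{rp1}.

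By Lemma \ref{lem:split} and \eqref{lip},
\[
\|B_\bm\|_{Y_\bm}\lesssim\|\Gamma(\bm\cdot\bv)B_\bm\|_{L^2(S^2)}\lesssim\|\Gamma(\bm\cdot\bo)B_\bm\|_{L^2(S^2)}+\|\bz\|^2\|B_\bm\|_{Y_\bm}.
\]
This gives \eqref{rp2}.

\emph{Proof of \eqref{rp3}.} Fix $j<k$, and let $n$ be the least integer allowed by Assumption \ref{A3}. Put $\mathbf a_i=(i+1)\be_k-i\be_j$ and $\mathbf b_i=(i+1)\be_j-i\be_k$, so that $\mathbf a_i\cdot\bo=\lambda_i$ and $\mathbf b_i\cdot\bo=\mu_i$.

For $\bm=\mathbf a_i$, the constraints in \eqref{g0} force the unprimed indices to be of type $\mathbf a$ and the primed ones to be of type $\mathbf b$. For $\bm=\mathbf b_i$ the roles are exchanged. So for these indices \eqref{g0} is the formula for $G_i$ and $G'_i$ in \eqref{rec}. If $i<n$ and $\lambda_i>0$, then $\Gamma(\lambda_i)G_i=0$, so $\mathcal T_{\mathbf a_i}(\lambda_i)G_i=R(\lambda_i)G_i$. By induction, $\psi_{\mathbf a_i}(0)=U_i$ and $\psi_{\mathbf b_i}(0)=W_i$ for $i<n$, and $g_{\mathbf a_n}(0,\psi(0))=G_n$.

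Hence $\Gamma(\lambda_n)B_{\mathbf a_n}(0)=\Gamma(\lambda_n)G_n\ne0$. For small $\bz$ we conclude that
\[
|z_jz_k|^{K+1}\le|z_jz_k|^{n+1}=|z_j|\,|\bz^{\mathbf a_n}|\lesssim\|\bz\|\,b(\bz).\qedhere
\]
\end{proof}

\section{Narrow wells and proofs of Proposition \ref{prop:gen} and Theorem \ref{thm:gen}}\label{sec:gen}

For a partition $\gamma$, let $|\gamma|$ be the sum of its parts and $\#\gamma$ their number. Expand $U_n$, $W_n$ and $G_n'$ as in \eqref{part}. Then \eqref{rec} becomes $U_\emptyset=\phi_k$, $W_\emptyset=\phi_j$ and
\begin{equation}\label{tree}
G_\gamma=\sum U_{\gamma_0}\prod_{i=1}^qU_{\gamma_i}W_{\gamma_i'},\qquad U_\gamma=-R(\lambda_{|\gamma|})G_\gamma,\qquad W_\gamma=-R(\mu_{|\gamma|})G'_\gamma .
\end{equation}
The sum is over $q\ge1$ and over the tuples of possibly empty partitions whose union with the part $q$ is $\gamma$. The function $G'_\gamma$ is obtained by exchanging $U$ and $W$.

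Let $V,j,k,n$ be as in Proposition \ref{prop:gen}. Put $\kappa=\sqrt{-\lambda}$, with $\kappa=-\im\sqrt\lambda$ for $\lambda>0$. Since $V$ has compact support, the identity $R=R_0-R_0V(1+R_0V)^{-1}R_0$ gives
\begin{equation}\label{kernel}
R(\lambda;x,y)=\frac{e^{-\kappa|x-y|}}{4\pi|x-y|}+O\big(e^{-\Re\kappa\,(|x|+|y|)}\big).
\end{equation}
Here $1+R_0V$ is inverted on $L^2$ of a ball containing the support of $V$, and it is entire in $\kappa$. So $R(\lambda)$ and \eqref{kernel} continue analytically to complex $\lambda$ near any positive number. The same holds for $e(x,\lambda,\theta)$.

Let $\Lambda$ be the union of two small circles around $\omega_j,\omega_k$ and of small closed real intervals around $\lambda_i,\mu_i$, $1\le i\le n$. Fix $\alpha>0$ such that $\phi_j,\phi_k=O(e^{-\alpha|x|})$, and such that $\Re\kappa\ge2\alpha$ on the circles and near the $\mu_i$. All estimates below are uniform in $\lambda\in\Lambda$.

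\subsection{Choice of the wells}

Let $\mathbb B$ be the unit ball. For $0\le\nu\in C_c^\infty(\mathbb B)$, $\nu\ne0$, set
\[
h=(-\Delta)^{-1}\nu>0,\qquad J_0=\int\nu h,\qquad J_q=\int h^{2q+2},\qquad\mathbf x=(J_q/J_0)_{q=1}^n .
\]
Write $\mathbf x^\gamma=\prod_{q\in\gamma}x_q$, and let $L$ be the number of partitions of $n$.

\begin{lemma}\label{lem:wells}
There are $\nu_1,\dots,\nu_L$, distinct points $y_1,\dots,y_L$, and directions $\theta_1,\dots,\theta_L$ such that $\phi_j(y_l)\phi_k(y_l)\ne0$ for all $l$ and the matrices $(\mathbf x_l^\gamma)_{l,\gamma\vdash n}$ and $(e(y_l,\lambda_n,\theta_i))_{i,l}$ are invertible.
\end{lemma}

\begin{proof}
Take $\nu=1$ on $\frac12\mathbb B$. Replace $h$ by $h+\zeta$ and $\nu$ by $\nu-\Delta\zeta$, with small $\zeta\in C_c^\infty(\frac12\mathbb B)$. The first variations of $J_0$ and $J_q$ are $2\int\zeta$ and $(2q+2)\int h^{2q+1}\zeta$. They are linearly independent, because $h$ is not constant on $\frac12\mathbb B$. So the attainable vectors $\mathbf x$ contain an open subset of $\R^n$. Distinct monomials are linearly independent on such a set, and this gives the $\nu_l$.

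Take any distinct $\theta_i$. The functions $e(x,\lambda_n,\theta_i)=e^{-\im\sqrt{\lambda_n}\theta_i\cdot x}+O(|x|^{-1})$ are linearly independent. They remain so on $\{\phi_j\phi_k\ne0\}$, which is dense by unique continuation. This gives the $y_l$.
\end{proof}

For small $r>0$ set
\[
A=r^{-4/5},\qquad t_r=1-A^{-1},\qquad w_r(x)=\sum_lr^{-2}\frac{\nu_l}{h_l}\Big(\frac{x-y_l}r\Big),\qquad V_t=V-tw_r\quad(0\le t\le t_r).
\]
The exponent is chosen so that, as $r\to0$,
\begin{equation}\label{scales}
Ar\to0,\qquad A^3r^2\to\infty,\qquad A^4r^3\to\infty .
\end{equation}

\subsection{The perturbed linear problem}

Let $\mathcal C=C(\overline{\mathbb B})^L$. Define $\mathcal Ju=(u(y_l+r\,\cdot))_l\in\mathcal C$ and, for $v\in\mathcal C$,
\[
\mathcal J'v=\sum_lr^{-2}\Big(\frac{\nu_l}{h_l}v_l\Big)\Big(\frac{\cdot-y_l}r\Big).
\]
Then $w_ru=\mathcal J'\mathcal Ju$ and $\|\mathcal J'v\|_{L^1}\lesssim r\|v\|$. By \eqref{kernel},
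\[
\mathcal JR(\lambda)\mathcal J'=\mathcal K+O(r),\qquad(\mathcal Kv)_l=(-\Delta)^{-1}(\nu_lv_l/h_l).
\]
Each block of $\mathcal K$ is compact, has a positive kernel, is self-adjoint on $L^2(\nu_lh_l^{-1}dx)$, and fixes $h_l>0$. By the Perron--Frobenius theorem, $1$ is its largest eigenvalue and is simple. The spectral projection is
\[
(Pv)_l=h_l\,J_{0,l}^{-1}\int\nu_lv_l .
\]
Thus $(1-t\mathcal K)^{-1}=(1-t)^{-1}P+O(1)$ on $[0,1)$. Since $Ar\to0$, a Neumann series gives
\begin{equation}\label{bs}
\|(1-t\mathcal JR\mathcal J')^{-1}\|\lesssim A\ \text{ on }[0,t_r],\qquad A^{-1}(1-t_r\mathcal JR\mathcal J')^{-1}\to P .
\end{equation}
By the resolvent identity, the resolvent and the plane waves of $V_t$ are
\[
R_t=S_tR,\qquad e^t=S_te,\qquad\text{where } S_t(\lambda):=1+tR(\lambda)\mathcal J'(1-t\mathcal JR(\lambda)\mathcal J')^{-1}\mathcal J .
\]

On the two circles, $\|R\mathcal J'\|_{\mathcal C\to L^2}\lesssim r$ and $\|\mathcal JR\|_{L^2\to\mathcal C}\lesssim1$. So $\|R_t-R\|_{L^2\to L^2}\lesssim Ar$. For $i=j,k$, the circle around $\omega_i$ therefore encloses exactly one eigenvalue $\omega_i^t=\omega_i+O(Ar)$ of $-\Delta+V_t$. It is simple and analytic in $t\in[0,t_r]$. The Riesz projection of $\phi_i$ is the real eigenfunction
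\begin{equation}\label{riesz}
\phi_i^t=\frac1{2\pi\im}\oint\frac{S_t(\lambda)\phi_i}{\lambda-\omega_i}\,d\lambda .
\end{equation}
The corresponding $\lambda_i^t$ and $\mu_i^t$ lie in $\Lambda$. We define $U^t_\gamma$, $W^t_\gamma$ and $G^t_\gamma$ by \eqref{tree} with these data. The eigenfunctions are not normalized, but this only multiplies all the $G_\gamma^t$, $\gamma\vdash n$, by a common nonzero factor. Set
\[
\mathcal D_r(t)=\det\Big(\int G_\gamma^t(x)\,e^t(x,\lambda_n^t,\theta_i)\,dx\Big)_{i,\ \gamma\vdash n}.
\]

\begin{lemma}\label{lem:an}
For fixed small $r$, the function $\mathcal D_r$ is real analytic on $[0,t_r]$.
\end{lemma}

\begin{proof}
Let $t$ vary in a thin complex neighborhood of $[0,t_r]$. The operator $1-t\mathcal JR\mathcal J'$ stays invertible. We have $\Re\kappa\ge-\delta$ at the $\lambda_i^t$, with $\delta>0$ as small as we wish, and $\Re\kappa\geq\frac32\alpha$ at the $\mu_i^t$.

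We claim that $e^t$ and the $U_\gamma^t$ are analytic with values in $e^{\delta|x|}L^\infty$, and that the $W_\gamma^t$ are analytic with values in $e^{-\alpha|x|}L^\infty$. This follows by induction from \eqref{kernel}. Indeed, each term of $G_\gamma^t$ contains a factor $W$, so it is $O(e^{-(\alpha-(n+1)\delta)|x|})$. Each term of $(G'_\gamma)^t$ contains two factors $W$, so it is $O(e^{-(2\alpha-n\delta)|x|})$. The integrals in $\mathcal D_r$ therefore converge uniformly.
\end{proof}

\subsection{Asymptotics at $t=t_r$}

From now on $t=t_r$ and $r\to0$. Let
\[
\mathfrak m(x)=1+\sum_l\frac{Ar}{r+|x-y_l|}.
\]
We say that a family of continuous functions $u_r$ has \emph{type} $\xi\in\C^L$ if $|u_r|\lesssim\mathfrak m$ and
\[
A^{-1}u_r(y_l+rX)\to\xi_lh_l(X)\quad\text{for all $l$ and all }X\in\R^3 .
\]
We call it \emph{decaying} if moreover $|u_r|\lesssim\mathfrak m\,e^{-\alpha|x|}$. Below, $\lambda\in\Lambda$ may depend on $r$.

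\begin{lemma}\label{lem:type}
\begin{itemize}
\item[(1)] Let $u_r$ be continuous and uniformly bounded, with $\mathcal Ju_r\to v$ in $\mathcal C$. Then $S_t(\lambda)u_r$ has type $(J_{0,l}^{-1}\int\nu_lv_l)_l$. It is decaying if $|u_r|\lesssim e^{-\alpha|x|}$ and $\Re\kappa\ge2\alpha$.
\item[(2)] Let $F_r$ be a product of $d\ge3$ families that have a type, at least one of them decaying. Let $\xi$ be the componentwise product of their types. Then $A^{-d}r^{-2}R_t(\lambda)F_r$ has type $(\xi_lJ_{0,l}^{-1}\int h_l^{d+1})_l$. It is decaying if $\Re\kappa\ge2\alpha$.
\item[(3)] If in (2) $d\ge4$, then $A^{-d}r^{-3}\int F_r\to\sum_l\xi_l\int h_l^d$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{kernel}, $|R\mathcal J'v|\lesssim A^{-1}\mathfrak m\|v\|$, with an extra factor $e^{-\alpha|x|}$ if $\Re\kappa\ge2\alpha$. Moreover,
\[
R\mathcal J'v\,(y_l+rX)=(-\Delta)^{-1}(\nu_lv_l/h_l)(X)+O(r\|v\|).
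\]
So (1) follows from \eqref{bs} and $(-\Delta)^{-1}\nu_l=h_l$.

For (2) and (3), split $\R^3$ into the balls $|x-y_l|\le Ar$ and their complement. On the complement $|F_r|\lesssim e^{-\alpha|x|}$. This part contributes $O(1)$ to $RF_r$ and to $\int F_r$, which is negligible by \eqref{scales}. On the balls,
\[
|A^{-d}F_r(y_l+rY)|\lesssim\langle Y\rangle^{-d},\qquad A^{-d}F_r(y_l+rY)\to\xi_lh_l(Y)^d .
\]
Dominated convergence gives (3).

For (2), write the kernel as $(4\pi|x-y|)^{-1}+O(1)$. On the balls the $O(1)$ part contributes $O(A^dr^3\log A)=o(A^dr^2)$. For the singular part, note that $\int|X-Y|^{-1}\langle Y\rangle^{-d}dY$ is bounded and tends to $0$ as $|X|\to\infty$. So $u_r=A^{-d}r^{-2}RF_r$ is bounded, and distinct wells do not interact in the limit. By dominated convergence,
\[
\mathcal Ju_r\to(\xi_l(-\Delta)^{-1}h_l^d)_l\quad\text{in }\mathcal C .
\]
If $\Re\kappa\ge2\alpha$, \eqref{kernel} also gives $|u_r|\lesssim e^{-\alpha|x|}$. Now apply (1), using $\int\nu_l(-\Delta)^{-1}h_l^d=\int h_l^{d+1}$.
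\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen}]
Set $\sigma_l=J_{0,l}^{-1}\int\nu_l$, $p_l=\sigma_l\phi_k(y_l)$ and $\tilde p_l=\sigma_l\phi_j(y_l)$. All these numbers are nonzero. By Lemma \ref{lem:type}(1), which is uniform in $\lambda$, and by \eqref{riesz}, the families $\phi_k^t$ and $\phi_j^t$ are decaying, of types $(p_l)$ and $(\tilde p_l)$. Likewise $e^t(\cdot,\lambda_n^t,\theta_i)$ has type $(\sigma_le(y_l,\lambda_n,\theta_i))_l$.

Let $\ell_\gamma=\prod_{q\in\gamma}A^{2q+1}r^2$. Define positive integers by $N_\emptyset=1$ and $N_\gamma=\sum N_{\gamma_0}\prod_iN_{\gamma_i}N_{\gamma_i'}$, with the sum as in \eqref{tree}. We argue by induction on $|\gamma|$, using Lemma \ref{lem:type}(2) with $d=2q+1$. In each term of \eqref{tree}, the part $q$ contributes the factor $-A^{2q+1}r^2J_{q,l}/J_{0,l}$. Hence $U_\gamma^t/\ell_\gamma$ has type
\[
\big((-1)^{\#\gamma}N_\gamma\,\mathbf x_l^\gamma\,p_l^{|\gamma|+1}\tilde p_l^{\,|\gamma|}\big)_l ,
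\]
and $W_\gamma^t/\ell_\gamma$ is decaying, of the same type with $p_l$ and $\tilde p_l$ exchanged.

For $\gamma\vdash n$, Lemma \ref{lem:type}(3) with $d=2q+2$ now gives
\[
\frac1{Ar\,\ell_\gamma}\int G_\gamma^t\,e^t(\cdot,\lambda_n^t,\theta_i)\,dx\ \to\ (-1)^{\#\gamma-1}N_\gamma\sum_{l}e(y_l,\lambda_n,\theta_i)\,\big(\sigma_lJ_{0,l}\,p_l^{n+1}\tilde p_l^{\,n}\big)\,\mathbf x_l^\gamma .
\]
The limit matrix is a product of the two invertible matrices of Lemma \ref{lem:wells} and two invertible diagonal matrices. So $\mathcal D_r(t_r)\ne0$ for small $r$.

Fix such an $r$. By Lemma \ref{lem:an}, $\mathcal D_r(t)\ne0$ for all sufficiently small $t>0$. As $t\to0$, $V_t\to V$ in $\mathcal S$. By Lemma \ref{lem:spec}, for small $t$ the numbers $\omega_j^t$ and $\omega_k^t$ are the $j$-th and $k$-th eigenvalues of $-\Delta+V_t$. Finally, $\mathcal D_r(t)\ne0$ implies that the continuous functions $\Gamma(\lambda_n)G_\gamma$ associated with $V_t$ are linearly independent.
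\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $\mathcal O_p$ be the set of $V$ for which there is a $K$ with the following two properties:
\begin{itemize}
\item Assumptions \ref{A1} and \ref{A2} hold;
\item for each pair $j<k$ there is a multiple $n\le K$ of $p$ such that $\lambda_n>0$ and the $\Gamma(\lambda_n)G_\gamma$, $\gamma\vdash n$, are linearly independent.
\end{itemize}
This set is open by Lemma \ref{lem:spec}.

To prove density, take a nonempty open subset of $\mathcal S$. By Lemma \ref{lem:spec} it contains a potential satisfying Assumptions \ref{A1} and \ref{A2} with $K=1$. For each pair choose a multiple $n$ of $p$ with $\lambda_n>0$. These inequalities persist in a neighborhood. Let $K\ge1$ bound all these $n$. By Lemma \ref{lem:spec} and the density of $C_c^\infty$, the neighborhood contains a compactly supported potential satisfying Assumptions \ref{A1} and \ref{A2} with this $K$. Apply Proposition \ref{prop:gen} to the pairs one after another. Small perturbations preserve the conditions already obtained, so we reach a point of $\mathcal O_p$.

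Now let $V\in\mathcal O_p$ and $g^{(p)}(0)\ne0$. In \eqref{part}, the partition $(p,\dots,p)$ of $n$ has coefficient $c_p^{n/p}\ne0$. By linear independence, $\Gamma(\lambda_n)G_n\ne0$. So Assumption \ref{A3} holds and Theorem \ref{thm:main} applies. The last statement follows from Baire's theorem in the Fr\'echet space $\mathcal S$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:spec}}\label{app}

The operator $(-\Delta+\kappa^2)^{-1}V$ is compact on $C_0(\R^3)$ and is norm continuous in $(\kappa,V)\in[0,\infty)\times\mathcal S$. Assumption \ref{A1} says that $1+(-\Delta)^{-1}V$ is invertible. This is an open condition. It is also dense, since it holds for $sV$ for all real $s$ outside a discrete set.

Near a potential satisfying Assumption \ref{A1}, a fixed interval $(-\delta,0]$ is free of eigenvalues. So the number of eigenvalues, counted with multiplicity, is locally constant, and Assumption \ref{A2} is open. The continuity statements follow from $R=R_0(1+VR_0)^{-1}$, the Riesz formula and \eqref{tree}.

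It remains to prove that Assumption \ref{A2} is dense. We may take $V\in C_c^\infty$ satisfying Assumption \ref{A1}. Suppose that $\phi,\phi'$ are real orthonormal eigenfunctions with the same eigenvalue. By unique continuation there is $w\in C_c^\infty$ with $\int w\phi\phi'\ne0$. The first order perturbation matrix of $V+tw$ on this eigenspace is then not scalar, so the eigenvalue splits. After finitely many steps all the eigenvalues are simple.

The derivative of $\bm\cdot\bo$ in the direction $w$ is $\int w\sum_jm_j\phi_j^2$. For large $\varrho$,
\[
\int_{|x|=\varrho}\phi_j^2\,dS\sim e^{-2\sqrt{|\omega_j|}\,\varrho}.
\]
The upper bound follows from $\phi_j=-R_0(\omega_j)V\phi_j$. For the lower bound, take a spherical harmonic component of $\phi_j$ that is nonzero outside the support of $V$; it is a multiple of a modified spherical Bessel function. Hence the $\phi_j^2$ are linearly independent. So each of the finitely many relations $\bm\cdot\bo=0$ can be destroyed by an arbitrarily small perturbation.\qed

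\end{document}
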